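\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,fullpage,algorithm,algpseudocode,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{thm}{Theorem}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\oS}{\overline{\Sigma}}
\newcommand{\ip}[1]{\langle #1\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}

\title{Robust and Private Estimation in Nearly-Linear\\ and Nearly-Matrix Multiplication Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the estimation of a $d$-dimensional distribution from $N$ samples when an $\eta$-fraction of them have been replaced by an adversary and the output must be differentially private. Previous efficient estimators with dimension-independent error either need more samples than necessary by a factor polynomial in $d$, or rely on semidefinite programming. We give estimators with neither drawback. Under concentrated differential privacy, we estimate a sub-Gaussian or heavy-tailed mean in time $\tO(Nd)$. We also learn a Gaussian to total variation distance $O(\eta\log 1/\eta)$ in time $\tO(T(N,d))$, where $T(N,d)$ is the cost of multiplying a $d\times N$ matrix by an $N\times d$ matrix. Under \emph{pure} differential privacy, we estimate a heavy-tailed mean in time $\tO(T(N,d))$. Here, even without outliers, the only known efficient estimators with $\tO(d)$ samples used the sum-of-squares exponential mechanism. When the parameters are polynomially bounded, all three results have nearly optimal error and sample complexity. The proofs combine a spectral filter that tolerates constant relative noise in its matrix-vector products with a Gaussian mechanism that achieves pure privacy by subtracting the data's second moment from the covariance of its noise.
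\end{abstract}

\section{Introduction}

Data collected from many people is often both sensitive and unreliable. An estimator for such data should be \emph{differentially private} (DP)~\cite{DMNS06}, and it should be \emph{robust} to an adversary who replaces an $\eta$-fraction of the samples. This paper concerns the running time needed to meet both requirements for mean and covariance estimation. In this section we assume that the norm of the mean and the conditioning of the covariance are polynomially bounded.

Each requirement can be met on its own at almost no computational cost. The mean of $\cN(\mu,I)$ can be estimated robustly to error $\tO(\eta)$ from $N=\tO(d/\eta^2)$ samples in time $\tO(Nd)$~\cite{DHL19}. Li and Ye~\cite{LY20} estimate a Gaussian covariance robustly in time $\tO(T(N,d))$, roughly the time needed to form the empirical covariance. On uncorrupted data, clipping and adding Gaussian noise gives fast and nearly sample-optimal estimators under concentrated DP~\cite{KLSU19,KSU20}.

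Much less is known when both are imposed. Liu, Kong, Kakade and Oh~\cite{LKKO21} privatized the filter of~\cite{DHL19}. Their algorithm takes time $\tO(Nd^2+d^3)$ and about $d^{3/2}$ samples, a loss that they trace to the cost of private principal component analysis. Later work reached $\tO(d)$ samples for the mean and $\tO(d^2)$ for the covariance~\cite{HKM22,AKTVZ23,HKMN23}. These algorithms solve sum-of-squares semidefinite programs, and in~\cite{HKM22,HKMN23} they do so inside a log-concave sampler. Recently, Ramsay~\cite{Ram26} gave a simple estimator under concentrated DP whose error grows as $\sqrt{d\eta}$, and left it open to improve this dependence while staying computationally tractable. So we ask: \emph{can robust and private estimators be nearly sample-optimal and also nearly as fast as the empirical mean and covariance?}

We show that they can.

\begin{thm}[informal, see Theorems~\ref{thm:mean} and~\ref{thm:gauss}]
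Given $N$ samples, an $\eta$-fraction of them corrupted, one can estimate the following. Here zCDP stands for zero-concentrated DP.
\begin{center}\normalfont
\begin{tabular}{lllll}
Target & Privacy & Error & Samples & Time\\ \hline
Mean, isotropic sub-Gaussian & $\rho$-zCDP & $O(\eta\sqrt{\log1/\eta})$ & $\tO\big(\frac{d}{\eta^2}+\frac{d}{\eta\sqrt\rho}\big)$ & $\tO(Nd)$\\[3pt]
Mean, covariance $\preceq I$ & $\rho$-zCDP & $O(\sqrt\eta)$ & $\tO\big(\frac{d}{\eta\sqrt\rho}\big)$ & $\tO(Nd)$\\[3pt]
Mean, covariance $\preceq I$ & pure $\eps$-DP & $O(\sqrt\eta)$ & $\tO\big(\frac{d}{\eta\eps}\big)$ & $\tO(T(N,d))$\\[3pt]
Gaussian, in total variation & $\rho$-zCDP & $O(\eta\log1/\eta)$ & $\tO\big(\frac{d^2}{\eta^2}+\frac{d^2}{\eta\sqrt\rho}\big)$ & $\tO(T(N,d))$
\end{tabular}
\end{center}
\end{thm}

Our starting point is the idea behind~\cite{LY20}. A filter that scores points along many directions at once, as quantum entropy scoring~\cite{DHL19} does, never needs the covariance matrix of its input. It needs only polylogarithmically many products of that matrix with vectors. Li and Ye use this to filter the tensors $X_i\otimes X_i$, whose covariance is too large to write down. We use it because the covariance is too large to \emph{release}. Privately releasing a $d\times d$ matrix to constant spectral error takes about $d^{3/2}$ samples, whereas releasing one vector takes about $d$.

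Two obstacles remain. The first is that a product $\frac1N\sum_i\ip{v,X_i}X_i$ has low sensitivity only if no point is strongly aligned with $v$, and power iteration seeks out exactly the directions of the outliers. We therefore filter between consecutive multiplications. The scores then come from a product $A_k\cdots A_1$ of decreasing, non-commuting matrices, in place of a matrix exponential. An elementary inequality (Lemma~\ref{lem:product}) shows that this still reduces the spectral norm by a constant factor in $O(\log d)$ steps, even if each multiplication suffers random noise as large as its result.

The second obstacle is that Gaussian noise does not give pure privacy, while Laplace noise costs another factor of $\sqrt d$. To release a sum $\sum_iu_i$, we add Gaussian noise of covariance $I-\gamma^{-1}\sum_iu_iu_i^\top$, and abort if this matrix is far from $I$. A new point shifts the output distribution, but it also narrows the distribution in the direction of the shift. As a result, the density increases by at most a factor $e^\gamma$ \emph{everywhere} (Lemma~\ref{lem:onesided}). Subsampling turns this one-sided bound into pure DP.

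\subsection{Related work}

Efficient robust estimation in high dimensions began with~\cite{DKKLMS16,LRV16}; see~\cite{DK23} for the filtering method and the regularity conditions that it uses. Fast algorithms appear in~\cite{CDG19,DHL19,CDGW19,LY20}. Filters based on powers of the current covariance appear in~\cite{JLST21,DKKLT22,DKPP22}, and are the closest non-private relatives of ours. Our reduction from covariance to mean estimation, and its implementation on tensors, are those of~\cite{CDGW19,LY20}. Private preconditioning was introduced in~\cite{KLSU19}, and Alabi et al.~\cite{AKTVZ23} combined it with a private mean estimator on tensors.

Besides the papers above, efficient robust and private estimators appear in~\cite{KMV22,AL22}, with larger powers of $d$ in the sample complexity. The best known sample bounds in polynomial time are those of Hopkins, Kamath, Majid and Narayanan~\cite{HKMN23}. The fast private estimators of~\cite{BHS23,KDH23} are not designed to tolerate a constant fraction of outliers.

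The noisy power method was analyzed by Hardt and Price~\cite{HP14}. Iterations that clip or filter individual contributions are used for private PCA in~\cite{LKJO22,NEN26,EN26}. The observation that subsampling converts one-sided privacy into DP is due to Ghazi, Kamath, Kumar, Manurangsi and Sealfon~\cite{GKKMS24}, who applied it to combinatorial problems. To our knowledge, the interleaved filter and the one-sided Gaussian mechanism are new.

\section{Formal Problem Statement and Our Results}

\paragraph*{The $\eta$-corruption model}
An \emph{$\eta$-corrupted sample} of size $N$ from $D$ is obtained by drawing $N$ independent points from $D$ and letting an adversary, who sees them all, replace at most $\eta N$ of them. We assume that $\eta>0$ is known and is below a small universal constant. It need only be an upper bound, so our theorems also apply to clean data, with $\eta$ chosen according to the desired accuracy.

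\paragraph*{Differential privacy}
Two datasets of size $N$ are \emph{neighbors} if they differ in one entry. An algorithm $\mathcal A$ is \emph{$(\eps,\delta)$-DP} if $\Pr[\mathcal A(X)\in E]\le e^\eps\Pr[\mathcal A(X')\in E]+\delta$ for all neighbors $X,X'$ and all events $E$. It is (pure) \emph{$\eps$-DP} if $\delta=0$. It is \emph{$\rho$-zCDP} if, for all neighbors and all $s>1$, the R\'enyi divergence of order $s$ between $\mathcal A(X)$ and $\mathcal A(X')$ is at most $\rho s$. These conditions concern all datasets, not only typical ones. We take $\eps,\rho\le1$ and $\delta\le0.01$.

\begin{fact}[see \cite{BS16}]\label{fact:dp}
Adding $\cN(0,I)$ to a function whose values on neighbors are within $\ell_2$ distance $\Delta$ is $(\Delta^2/2)$-zCDP. For each of the three notions, the parameters add under adaptive composition. Every $\rho$-zCDP algorithm is $(\rho+2\sqrt{\rho\log1/\delta},\delta)$-DP.
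\end{fact}

\subsection{Our Main Results}

Pure and concentrated privacy require prior bounds on the parameters. We denote them by $\Lambda,\kappa\ge2$.

\begin{thm}[Mean estimation]\label{thm:mean}
Let $D$ be a distribution on $\R^d$ with mean $\mu$, where $\|\mu\|\le\Lambda$. Suppose that either
\begin{enumerate}
\item[(a)] $D$ has covariance $\preceq I$, in which case let $\alpha=\sqrt\eta$ and $n_0=d/\eta$; or
\item[(b)] $D$ is $O(1)$-sub-Gaussian with covariance $I$, in which case let $\alpha=\eta\sqrt{\log1/\eta}$ and $n_0=d/\eta^2$.
\end{enumerate}
From an $\eta$-corrupted sample of size $N$, one can compute $\widehat\mu$ with $\|\widehat\mu-\mu\|=O(\alpha)$, with probability at least $0.9$:
\begin{enumerate}
\item under $\rho$-zCDP, in time $\tO(Nd\log\Lambda)$, if $N\ge\tO\big(n_0+\frac{d}{\eta\sqrt\rho}+\frac{\sqrt{d\log\Lambda}}{\sqrt\rho}\big)$;
\item under $\eps$-DP, in time $\tO(T(N,d)\log\Lambda)$, if $N\ge\tO\big(\frac{n_0+d\log\Lambda}{\eps}\big)$;
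\item under $(\eps,\delta)$-DP, in time $\tO(Nd\log\Lambda\log\frac1\delta)$, with $N$ as in item 2.
\end{enumerate}
\end{thm}

\begin{thm}[Learning a Gaussian]\label{thm:gauss}
Let $D=\cN(\mu,\Sigma)$ with $\|\mu\|\le\Lambda$ and $I\preceq\Sigma\preceq\kappa I$. From an $\eta$-corrupted sample of size $N$, one can compute a Gaussian within total variation distance $O(\eta\log1/\eta)$ of $D$, with probability at least $0.9$:
\begin{enumerate}
\item under $\rho$-zCDP, in time $\tO(T(N,d)\log\kappa\Lambda)$, if
$N\ge\tO\big(\frac{d^2}{\eta^2}+\frac{d^2}{\eta\sqrt\rho}+\frac{d^2\sqrt{\log\kappa}+\sqrt{d\log\Lambda}}{\sqrt\rho}\big)$;
\item under $\eps$-DP, in time $\tO(T(N,d^2)\log\kappa\Lambda)$, if $N\ge\tO\big(\frac{d^2}{\eta^2\eps}+\frac{d^2\log\kappa+d\log\Lambda}{\eps}\big)$;
\item under $(\eps,\delta)$-DP, in time $\tO(T(N,d)\log(\kappa\Lambda)\log\frac1\delta)$, with $N$ as in item 2.
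\end{enumerate}
\end{thm}

Some comments are in order.

First, the errors equal those of the non-private algorithms of~\cite{DHL19,LY20} up to constants. For polynomial $\Lambda$ and $\kappa$, the times in item 1 are, up to logarithms, those of the empirical mean and covariance. By Fact~\ref{fact:dp}, item 1 of Theorem~\ref{thm:mean}(b) gives $(\eps,\delta)$-DP with $\tO(d/\eta^2+d\sqrt{\log(1/\delta)}/(\eta\eps))$ samples. Compared with~\cite{LKKO21}, this saves a factor of $\sqrt{d\log1/\delta}$ in the privacy term and a factor of $d$ in the time per sample.

Second, for polynomial $\Lambda$ and $\kappa$, the sample bounds in item 1 are optimal up to logarithms, even on clean data. For polynomially small $\delta$, error $\alpha$ under $(\eps,\delta)$-DP requires $\widetilde\Omega(d/\alpha^2+d/(\alpha\eps))$ samples for a Gaussian mean~\cite{KLSU19}, $\widetilde\Omega(d^2/\alpha^2+d^2/(\alpha\eps))$ for a Gaussian covariance~\cite{KMS22}, and $\widetilde\Omega(d/(\alpha^2\eps))$ for a heavy-tailed mean~\cite{Nar23}. These bounds transfer to zCDP by Fact~\ref{fact:dp}. The last one also shows that items 2 and 3 of Theorem~\ref{thm:mean}(a) are nearly sample-optimal. In particular, item 2 replaces the sum-of-squares exponential mechanism of~\cite{HKM22} by polylogarithmically many matrix multiplications.

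Finally, we do not improve on~\cite{HKMN23} in every respect. Under pure DP, their slower algorithm estimates a Gaussian mean from $\tO(d/\eta^2+d/(\eta\eps))$ samples. Our $\tO(d/(\eta^2\eps))$ matches this when $\eps$ or $\eta$ is constant, but not in general, and the same holds for covariances. Closing this gap with a fast algorithm remains open. They also obtain exponentially small failure probability, and under $(\eps,\delta)$-DP they need no prior bounds. We have not optimized constants or logarithms.

\section{Mathematical Preliminaries}

\subsection{Notation}
We write $\|\cdot\|$ for the Euclidean and spectral norms, $\|\cdot\|_F$ for the Frobenius norm, and $\ip{A,B}=\tr(A^\top B)$. Datasets are multisets. The notation $\tO$ hides polylogarithmic factors in its argument and in $d$, $1/\eta$, $\log\Lambda$ and $\log\kappa$. A condition $N\ge\tO(\cdot)$ means that $N$ exceeds a suitable bound of that form. We count exact real operations, including Gaussian sampling, and all time bounds hold on every input. We let $T(N,d)\ge Nd$ bound the cost of a matrix product whose three dimensions are at most $N,d,d$, in any order. Throughout, $c=10^{-5}$, and $C$ denotes a large enough universal constant.

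\subsection{Noisy Averaging Oracles}

Our estimators access a dataset $S$ only through noisy averages. These are normalized by a public number $n\ge1$, the \emph{nominal size}, which may differ slightly from $|S|$.

\begin{definition}
A \emph{query} is a vector-valued function $\phi$ of one data point, together with a noise level $\sigma>0$. Put $u_x=\phi(x)/(n\sigma)$. The \emph{width} of the query is $\max_{x\in S}\|u_x\|$, and its \emph{load} is $\|\sum_{x\in S}u_xu_x^\top\|$. An \emph{admissible oracle} answers with a fresh draw from
\[
\cN\Big(\frac1n\sum_{x\in S}\phi(x),\ \sigma^2\Gamma\Big),\qquad (1-c/2)I\preceq\Gamma\preceq I,
\]
where $\Gamma$ is determined by $S$, the query, and its position in the sequence of queries.
\end{definition}

A \emph{query algorithm} makes a fixed number $Q$ of queries, each determined by its own coins and the earlier answers. It declares in advance positive numbers $(a_i,b_i)_{i\le Q}$. We say that it \emph{succeeds on $S$ with probability $1-\beta$} if, against every admissible oracle, the following holds with probability at least $1-\beta$: the output has the claimed accuracy, and for each $i$ the $i$-th query has width at most $a_i$ and load at most $b_i$.

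The next theorem, proved in Appendix~\ref{app:privacy}, makes any such algorithm private.

\begin{theorem}[Private oracles]\label{thm:oracle}
Let $X$ be a dataset of size $N$. A query algorithm whose queries have dimension at most $m\le N$ can be implemented in the following ways.
\begin{enumerate}
\item If $\sum_ia_i^2\le\rho/2$, it has a $\rho$-zCDP implementation, with $S=X$ and $n=N$.
\item If $\sum_i(a_i+b_i)\le c/8$, it has an $\eps$-DP implementation. Here $S$ contains each point of $X$ independently with probability $q=\eps/400$, and $n=qN$.
\item Under the condition of item 2, it has an $(\eps,\delta)$-DP implementation with the same $S$ and $n$.
\end{enumerate}
Conditioned on $S$, if the query algorithm succeeds with probability $1-\beta$, then the implementation is accurate with probability at least $0.98-\beta$.

Let $\Phi$ be the matrix with columns $\phi(x)$, $x\in S$. In item 2, a query costs $\tO(T(N,m))$ given $\Phi$. In items 1 and 3, it requires the column norms of $\Phi$ and, respectively, $O(1)$ and $O(\log(mQ/\delta))$ vector operations and matrix-vector products with $\Phi$ or $\Phi^\top$.
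\end{theorem}

\section{Proof of Theorems~\ref{thm:mean} and~\ref{thm:gauss}}

By Theorem~\ref{thm:oracle}, it suffices to design accurate query algorithms whose queries are few, and have small width and load. We state the ingredients here and combine them. Their proofs are in the appendices.

\subsection{Deterministic Regularity Conditions}

We use a version of the usual stability condition.

\begin{definition}
A dataset $S\subset\R^m$ is \emph{$(\eta,\xi,R)$-good for $\mu$} if it has a partition $S=G\cup B$ with $|B|\le\eta n$, with $\big||G|-n\big|\le\sqrt\eta\,n$, and with $\|x-\mu\|\le R$ on $G$, such that
\begin{enumerate}
\item[(G1)] $\big\|\frac1n\sum_{x\in G}(x-\mu)\big\|\le\sqrt{\eta\xi}$;
\item[(G2)] $\big\|\frac1n\sum_{x\in G}(x-\mu)(x-\mu)^\top-I\big\|\le\xi$;
\item[(G3)] $\frac1n\sum_{x\in G}f_x(x-\mu)(x-\mu)^\top\preceq\xi I$ for all $f\in[0,1]^G$ with $\sum_xf_x\le2\eta n$.
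\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:sample}
Take an $\eta$-corrupted sample of size $N$ from a distribution on $\R^m$ with mean $\mu$. Let $S$ contain each point independently with probability $q\in(0,1]$, and let $n=qN$. Each of the following holds with probability at least $0.99$.
\begin{enumerate}
\item[(a)] If the covariance is $\preceq I$ and $n\ge\tO(m/\eta)$, then $S$ is $(3\eta,C,C\sqrt{m/\eta})$-good for $\mu$.
\item[(b)] Let $\theta\in\{1,2\}$. Suppose that the covariance is $I$, and that $\Pr[|\ip{v,X-\mu}|>s]\le2e^{-\Omega(s^\theta)}$ for all unit $v$ and all $s>0$. If $n\ge\tO(m/\eta^2)$, then $S$ is $(3\eta,\,C\eta\log^{2/\theta}(1/\eta),\,C\sqrt m\log(mn))$-good for $\mu$.
\end{enumerate}
\end{lemma}

Goodness survives all nearly isometric contractions simultaneously. This lets us choose preconditioners using the same data.

\begin{lemma}\label{lem:linear}
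If $S$ is $(\eta,\xi,R)$-good for $\mu$ and $(1-\zeta)I\preceq PP^\top\preceq I$, then $PS$ is $(\eta,\xi+\zeta,R)$-good for $P\mu$.
\end{lemma}

\subsection{Algorithm Description}

A standard coordinate-wise search supplies a starting point.

\begin{lemma}[Coarse location]\label{lem:locate}
Let $S\subset\R^m$ be $(\eta,\xi,R)$-good for $\mu$, with $\eta\le c/2$, $\xi=O(1)$ and $\|\mu\|\le\Lambda$. A query algorithm \textsc{Locate} finds a point within $O(\sqrt m)$ of $\mu$, succeeding with probability $0.995$. It makes $O(\log\Lambda)$ queries, with $a_i=\tO(\sqrt m)/n$ and $b_i=\tO(m)/n$.
\end{lemma}

The main subroutine is the following filter, which we analyze in Appendix~\ref{app:filter}.

\begin{theorem}[Filtering with noisy averages]\label{thm:filter}
Let $S\subset\R^m$ be $(\eta,\xi,R)$-good for $\mu$, with $\eta\le c/2$ and $\|\mu\|\le R$. Let $L=C\log(2mn(2+R^2/\xi)/\beta)$. The query algorithm $\textsc{Filter}(\eta,\xi,R)$ finds a point within $\sqrt{\eta\xi/c}$ of $\mu$, succeeding with probability $1-\beta$. It makes $O(L^4)$ queries, with
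\[
a_i=\frac{O(L^{3/2})}{n}\Big(R\sqrt{\frac{m}{\eta\xi}}+\frac1\eta\Big),\qquad
b_i=O(L^3)\,\frac{m(1+1/\xi)}{\eta n}.
\]
\end{theorem}

In both subroutines, evaluating the queries takes time $O(m)$ per point per query, amortized over the run.

\begin{proof}[Proof of Theorem~\ref{thm:mean}]
Let $S$ and $n$ be as in the relevant item of Theorem~\ref{thm:oracle}. In every case $n\ge\tO(n_0)$, so with probability $0.99$ the set $S$ is good, by Lemma~\ref{lem:sample} (with $\theta=2$ in case (b)). Run \textsc{Locate}, move the origin to its output, and run \textsc{Filter} with $\beta=0.005$. Enlarging $R$ by a constant factor ensures $\|\mu\|\le R$ after the translation. The error is $O(\sqrt{\eta\xi})=O(\alpha)$.

In case (a), $\xi=\Theta(1)$ and $R=O(\sqrt{d/\eta})$. In case (b), $\xi\ge\eta$ and $R=O(\sqrt d\log(dn))$. In both cases, up to polylogarithmic factors, the queries of \textsc{Filter} have $a_i\le d/(\eta n)$ and $b_i\le n_0/n$. Including \textsc{Locate}, and again up to polylogarithmic factors,
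\[
\sum_ia_i^2\le\frac{d^2/\eta^2+d\log\Lambda}{n^2},\qquad \sum_i(a_i+b_i)\le\frac{n_0+d\log\Lambda}{n}.
\]
The assumed bounds on $N$ therefore give the hypotheses of Theorem~\ref{thm:oracle}. That theorem yields the privacy guarantees and the running times. The total failure probability is at most $0.04$.
\end{proof}

For covariances we follow the two-phase refinement of~\cite{CDGW19,LY20}. We identify the symmetric $d\times d$ matrices, under the Frobenius norm, with $\R^m$ for $m=d(d+1)/2$. In Algorithm~\ref{alg:cov}, $\xi_0=C\eta\log^2(1/\eta)$ and $R=Cd\log(dn)$. The failure probabilities of the calls to \textsc{Filter} are equal and sum to $0.01$.

\begin{algorithm}[ht]
\caption{Covariance estimation from noisy averages}\label{alg:cov}
\begin{algorithmic}[1]
\Procedure{Refine}{$\eta',\xi$}
\State Factor $\oS=VV^\top$, and let $Z(x)=V^{-1}xx^\top V^{-\top}/\sqrt2$.
\State Let $\nu$ be the output of $\textsc{Filter}(\eta',\xi,R)$ on the points $Z(x)$.
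\State $s\gets\sqrt{2\eta'\xi/c}$ and $\widehat\Sigma\gets\sqrt2\,V\nu V^\top$.
\State $\oS\gets\widehat\Sigma+s\oS$, provided this matrix is positive definite.
\EndProcedure
\State $\oS\gets\kappa I$ and $\zeta\gets1$.
\State Repeat $\lceil\log_2\kappa\rceil$ times: $\textsc{Refine}(c/100,\,3)$. \Comment{First phase}
\State Repeat $\lceil\log_2\log_2(1/\eta)\rceil+1$ times: $\textsc{Refine}(6\eta,\,\xi_0+2\zeta)$, then $\zeta\gets6s$. \Comment{Second phase}
\State \Return $\widehat\Sigma$ and $\oS$.
\end{algorithmic}
\end{algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:gauss}]
We use Theorem~\ref{thm:oracle} twice, each time with half of the privacy parameters. The first use runs Algorithm~\ref{alg:cov} on the differences $(X_{2i}-X_{2i-1})/\sqrt2$, where we may assume that $N$ is even. These form a $2\eta$-corrupted sample from $\cN(0,\Sigma)$, and neighboring inputs give neighboring lists of differences.

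\emph{One refinement.} For $g\sim\cN(0,I)$ and symmetric $H$, the variable $g^\top Hg/\sqrt2$ has variance $\|H\|_F^2$. By the Hanson--Wright inequality, it has sub-exponential tails on that scale. So by Lemma~\ref{lem:sample}(b) with $\theta=1$, the points $Z_0(x)=\Sigma^{-1/2}xx^\top\Sigma^{-1/2}/\sqrt2$ are $(6\eta,\xi_0,R)$-good for $I/\sqrt2$ with probability $0.99$. Assume this, and assume that every call to \textsc{Filter} whose hypotheses hold succeeds.

Suppose that $\Sigma\preceq\oS$. Put $P=V^{-1}\Sigma^{1/2}$ and $\Sigma'=PP^\top\preceq I$. Then $Z(x)=PZ_0(x)P^\top$. The map $H\mapsto PHP^\top$ composed with its adjoint is $H\mapsto\Sigma'H\Sigma'$, whose eigenvalues are pairwise products of those of $\Sigma'$. Lemma~\ref{lem:linear} therefore gives two goodness statements for the points $Z(x)$. Both are for the center $\Sigma'/\sqrt2$, whose norm is at most $R$.
\begin{itemize}
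\item The points are $(6\eta,2,R)$-good. They are hence $(c/100,3,R)$-good, because (G2) with $\xi=2$ implies (G3) with $\xi=3$ for every $f\in[0,1]^G$.
\item If $\Sigma'\succeq(1-\zeta)I$, the points are $(6\eta,\xi_0+2\zeta,R)$-good.
\end{itemize}
When \textsc{Refine} is called with valid parameters, Theorem~\ref{thm:filter} gives $\|\sqrt2\nu-\Sigma'\|_F\le s$. The updated bound $\oS_{\rm new}$ then satisfies
\begin{equation}\label{eq:refine}
\Sigma\preceq\oS_{\rm new}\preceq\Sigma+2s\oS .
\end{equation}

\emph{The two phases.} Initially $\Sigma\preceq\oS\preceq\kappa\Sigma$. In the first phase $s\le1/4$, so after $j$ rounds $\oS\preceq(2+2^{-j}\kappa)\Sigma$. The phase ends with $\oS\preceq3\Sigma$.

In the second phase, $6s\le1$ whenever $\zeta\le1$, since $\eta$ is small. By~\eqref{eq:refine}, $\oS_{\rm new}\preceq(1+6s)\Sigma$. Thus the invariants $\oS\preceq3\Sigma$ and $\Sigma'\succeq(1-\zeta)I$ persist. For a suitable $\zeta_*=\Theta(\eta\log1/\eta)$, we have
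\[
\zeta_{\rm new}^2=O(\eta\xi_0+\eta\zeta)\le\zeta_*\max(\zeta,\zeta_*).
\]
Each round therefore halves $\log\max(1,\zeta/\zeta_*)$, and $\zeta\le2\zeta_*$ both before and after the last round. In that round,
\[
\|\Sigma^{-1/2}\widehat\Sigma\Sigma^{-1/2}-I\|_F\le\|\Sigma^{-1/2}V\|^2\,s\le3s=O(\eta\log1/\eta).
\]

Up to polylogarithmic factors, the first phase makes $\log\kappa$ queries with $a_i,b_i\le d^2/n$. The second phase makes polylogarithmically many, with $a_i\le d^2/(\eta n)$ and $b_i\le d^2/(\eta^2n)$ up to such factors. So the assumed bounds on $N$ give the hypotheses of Theorem~\ref{thm:oracle}.

\emph{The mean.} Factor the final bound as $\oS=VV^\top$, and run the algorithm of Theorem~\ref{thm:mean} on the points $V^{-1}X_i$. By Lemma~\ref{lem:sample}(b) for the points $\Sigma^{-1/2}X_i$ and Lemma~\ref{lem:linear}, its dataset is good for $V^{-1}\mu$ with $\xi=O(\eta\log1/\eta)$. Also $\|V^{-1}\mu\|\le\Lambda$, because $\oS\succeq I$. Multiplying the output by $V$ gives $\widehat\mu$ with $\|\Sigma^{-1/2}(\widehat\mu-\mu)\|=O(\eta\sqrt{\log1/\eta})$.

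The KL divergence between $\cN(\widehat\mu,\widehat\Sigma)$ and $D$ is thus $O(\eta^2\log^21/\eta)$, and Pinsker's inequality gives the claimed error. Each of the two stages fails with probability at most $0.04$. The time in item 2 follows from Theorem~\ref{thm:oracle} with $m\le d^2$. The times in items 1 and 3 follow from Lemma~\ref{lem:tensor}.
\end{proof}

\appendix

\section{Proofs of Lemmas~\ref{lem:sample}, \ref{lem:linear} and~\ref{lem:locate}}

These arguments are standard. We include them because our datasets are subsampled.

\begin{proof}[Proof of Lemma~\ref{lem:sample}]
Take $\mu=0$. Below, ``typically'' means with probability at least $0.999$. Since $\eta n$ is large, typically $n\pm O(\sqrt n)$ indices are kept, and at most $2\eta n$ of them were corrupted. The kept indices are independent of the sample. So, given these indices, the corresponding original points $X_i$ are i.i.d. All sums below run over them. We will obtain $G$ by discarding at most $3\eta n$ of these points, including all that were replaced, which gives the conditions on $|G|$ and $|B|$.

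(a) Let $R=C\sqrt{m/\eta}$ and $X_i'=X_i\one[\|X_i\|\le R]$. We have $\Pr[\|X_i\|>R]\le\eta/C^2$, so typically at most $\eta n$ points are truncated. By Cauchy--Schwarz, $\|\E X_i'\|\le\sqrt\eta$. By Chebyshev's inequality, typically
\[
\Big\|\frac1n\sum X_i'\Big\|=O(\sqrt\eta+\sqrt{m/n})=O(\sqrt\eta).
\]
As $n\gg R^2\log(2m)$, the matrix Chernoff bound shows that typically $\frac1n\sum X_i'X_i'^\top\preceq O(1)\,I$. Let $G$ consist of the points that were neither truncated nor replaced. Then (G2) and (G3) hold with $\xi=O(1)$. By Cauchy--Schwarz, deleting the replaced points changes the average by $O(\sqrt\eta)$, which gives (G1).

(b) Let $R=C\sqrt m\log(mn)$. A union bound over coordinates gives $\Pr[\|X_i\|>R]\le n^{-4}$. So typically all norms are at most $R$. Since fourth moments are bounded, truncation at $R$ changes $\E X_iX_i^\top$ by $O(n^{-2})$ in norm. The Chebyshev and matrix Bernstein inequalities then show that typically
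\[
\Big\|\frac1n\sum X_i\Big\|=O(\sqrt{m/n})\le\eta,\qquad
\Big\|\frac1n\sum X_iX_i^\top-I\Big\|=O\big(R\sqrt{\log(2m)/n}\big)\le\eta .
\]
Choose $h=\Theta(\log^{2/\theta}(1/\eta))$ so that $\E\min(\ip{v,X_i}^2,h)\ge1-\eta$ for all unit $v$. The function $s\mapsto\min(s^2,h)$ is $2\sqrt h$-Lipschitz. By symmetrization and contraction, $\frac1n\sum\min(\ip{v,X_i}^2,h)$ is typically within $O(\sqrt{hm/n})$ of its expectation for all unit $v$ at once, and is therefore at least $1-2\eta$. Subtracting this from the second moment gives $\frac1n\sum(\ip{v,X_i}^2-h)_+\le3\eta$. Hence, for weights $f_i\in[0,1]$ of total at most $6\eta n$,
\[
\frac1n\sum f_i\ip{v,X_i}^2\le6\eta h+3\eta .
\]
Let $G$ consist of the unreplaced points. The last display gives (G3). It also shows that deleting the replaced points changes the second moment by $O(\eta h)$ and, by Cauchy--Schwarz, the average by $O(\eta\sqrt h)$. This gives (G2) and (G1).
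\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:linear}]
As $\|P\|\le1$, the radius, (G1) and (G3) are preserved. For (G2), use $\|PHP^\top-I\|\le\|H-I\|+\|PP^\top-I\|$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:locate}]
Keep a closed interval for each coordinate $j$, initially $[-\Lambda,\Lambda]$, and let $y_j$ be its midpoint. In each of $Q=\lceil\log_22\Lambda\rceil$ rounds, query $\phi(x)=(\one[x_j\le y_j])_{j\le m}$ with $\sigma=1/(4\sqrt{L})$, where $L=2\log(400mQ)$. Keep the left half of the $j$-th interval if the $j$-th answer is at least $1/2$, and the right half otherwise. With probability $0.995$, every noise coordinate is at most $1/4$ in absolute value.

Let $s=\sqrt{20(1+\xi)}$. By (G2), at most $0.1n$ points of $S$ have $|x_j-\mu_j|>s$. Also $0.9n\le|S|\le2n$. So we keep the right half if $y_j<\mu_j-s$, and the left half if $y_j>\mu_j+s$. The interval therefore always meets $[\mu_j-s,\mu_j+s]$, and its final length is at most $1$. Output the midpoints. Each query has width at most $4\sqrt{mL}/n$, and hence load at most $32mL/n$.
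\end{proof}

\section{Proof of Theorem~\ref{thm:filter}}\label{app:filter}

\subsection{The Interleaved Filter}

The filter maintains a center $\nu$ and a weight function $w:\R^m\to[0,1]$. Both are determined by its coins and the answers so far. In particular, $w$ is defined on all of $\R^m$, and the filter never looks at $S$ directly. Write $z_x=x-\nu$, and let
\[
A(w,\nu)=\frac1n\sum_{x\in S}w(x)z_xz_x^\top-(1-3\xi)I .
\]
Set $p=\lceil\log_22m\rceil$, $K=4p$, $r=\lceil L\rceil$ and $J=\lceil\log_2(1+R^2/\xi)\rceil$. All four are $O(L)$, so Algorithm~\ref{alg:filter} makes $O(L^4)$ queries.

\begin{algorithm}[ht]
\caption{$\textsc{Filter}(\eta,\xi,R)$}\label{alg:filter}
\begin{algorithmic}[1]
\State $\nu\gets0$ and $w(x)\gets\one[\|x\|\le2R]$.
\For{epoch $i=J,J-1,\dots,0$}
 \State $\lambda\gets2^i\xi/c$ and $t\gets4c\lambda/\eta$.
 \For{step $k=1,\dots,p$}
  \For{each of $r$ independent chains}
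   \State Draw $v_1\sim\cN(0,I/(2m))$.
   \For{$j=1,\dots,k-1$}
    \State Query $\phi(x)=\frac{16}{\lambda}w_j(x)\ip{v_j,z_x}z_x$ with $\sigma^2=1/(2m)$. \label{l:mult}
    \State $v_{j+1}\gets\text{answer}-\frac{16}{\lambda}(1-3\xi)v_j$.
   \EndFor
  \EndFor
  \State Let $U$ be the average of $v_kv_k^\top$ over the chains, and let $\tau(x)=z_x^\top Uz_x$.
  \State $w(x)\gets0$ wherever $\tau(x)>Kt$. \label{l:hard}
  \For{each of $K$ rounds}
   \State Query $\phi(x)=w(x)\tau(x)\one[\tau(x)>t]$ with $\sigma=c\lambda/\sqrt L$. \label{l:tail}
   \State If the answer exceeds $17c\lambda$, multiply $w(x)$ by $1-\frac{\tau(x)}{Kt}$ wherever $t<\tau(x)\le Kt$. \label{l:soft}
  \EndFor
  \State $w_k\gets w$.
 \EndFor
 \State Query $\phi(x)=w(x)z_x$ with $\sigma^2=\eta\lambda/(4mL)$. \label{l:center}
 \State $\nu\gets$ the projection of $\nu+\text{answer}$ onto the ball of radius $R$ about $0$.
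\EndFor
\State \Return $\nu$.
\end{algorithmic}
\end{algorithm}

The matrix $U$ is stored as a list of $r$ vectors. An implementation caches $w_j(x)$ and $\tau(x)$ for $x\in S$, which gives the evaluation cost stated after Theorem~\ref{thm:filter}.

\subsection{Two Ingredients}

The first lemma plays the role of the regret bound for matrix multiplicative weights.

\begin{lemma}\label{lem:product}
If $A_1\succeq A_2\succeq\dots\succeq A_p\succeq0$, then $\|A_p\cdots A_1\|\ge\|A_p\|^p$.
\end{lemma}

\begin{proof}
We may assume that $s=\|A_p\|>0$. Let $A\succeq0$, and let $u$ be a unit vector with $u^\top Au\ge s$. Then $\|Au\|\ge s$. Moreover, $u^\top A^3u\ge(u^\top A^2u)(u^\top Au)$, by Chebyshev's association inequality in the eigenbasis of $A$. So $u'=Au/\|Au\|$ also satisfies $u'^\top Au'\ge s$, and this remains true if $A$ is replaced by a larger matrix.

Start from a top eigenvector $u$ of $A_p$, and apply this observation to $A_p,A_{p-1},\dots,A_1$ in turn. We get $\|A_1\cdots A_pu\|\ge s^p$. Now transpose.
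\end{proof}

Call $w$ \emph{safe} if $\sum_{x\in G}(1-w(x))\le2\eta n$. Split $A(w,\nu)=A_G+A_B$, where $A_B=\frac1n\sum_{x\in B}w(x)z_xz_x^\top$.

\begin{lemma}\label{lem:safe}
Let $w$ be safe, and let $\Delta=\mu-\nu$. Then $0\preceq A_G\preceq(5\xi+3\|\Delta\|^2)I$, so that $0\preceq A_B\preceq A(w,\nu)$. Moreover,
\[
\Big\|\nu+\frac1n\sum_{x\in S}w(x)z_x-\mu\Big\|\le2\sqrt\eta\,\|\Delta\|+3\sqrt{\eta\xi}+\sqrt{\eta\|A(w,\nu)\|}.
\]
\end{lemma}

\begin{proof}
Let
\[
W=\frac1n\sum_Gw(x),\qquad g=\frac1n\sum_Gw(x)(x-\mu),\qquad H=\frac1n\sum_Gw(x)(x-\mu)(x-\mu)^\top .
\]
Then $|W-1|\le\sqrt\eta+2\eta\le2\sqrt\eta$. Apply (G3) with $f=1-w$. Together with (G2), it gives $(1-2\xi)I\preceq H\preceq(1+\xi)I$. Together with (G1) and Cauchy--Schwarz, it gives $\|g\|\le3\sqrt{\eta\xi}$. For a unit vector $u$,
\[
u^\top A_Gu=u^\top Hu-(1-3\xi)+2\ip{g,u}\ip{\Delta,u}+W\ip{\Delta,u}^2 .
\]
The sum of the last two terms is at least $-\|g\|^2/W\ge-\xi$, and at most $\|g\|^2+(1+W)\|\Delta\|^2\le\xi+3\|\Delta\|^2$. This proves the first claim.

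The vector in the second claim equals $(W-1)\Delta+g+\frac1n\sum_Bw(x)z_x$. By Cauchy--Schwarz, its last term has norm at most $\sqrt{\eta\|A_B\|}$.
\end{proof}

\subsection{Analysis of the Filter}

Within an epoch, let $w_0$ be the initial weights, and put $A_k=A(w_k,\nu)$. Weights only decrease, so $A_0\succeq A_1\succeq\cdots$. Define
\begin{equation}\label{eq:Y}
Y_1=\frac{I}{2m},\qquad Y_{k+1}=\Big(\frac{16}{\lambda}\Big)^2A_kY_kA_k+\frac{I}{2m}.
\end{equation}

\paragraph{Random events.}
Condition on everything before step $k$. This fixes $A_0,\dots,A_{k-1}$ and $Y_1,\dots,Y_k$, and the $r$ chains of the step are independent. In each chain, $v_{j+1}$ equals $\frac{16}\lambda A_jv_j$ plus noise. Given the past, the noise is a centered Gaussian whose covariance lies between $(1-c/2)I/(2m)$ and $I/(2m)$. By induction on $j$,
\[
(1-c/2)Y_j\preceq\E v_jv_j^\top\preceq Y_j,\qquad \E e^{\ip{u,v_j}}\le e^{u^\top Y_ju/2}\quad\text{for all }u .
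\]
Let $H=\sum_lh_lh_l^\top\succeq0$ be fixed. By the triangle inequality, $v_k^\top Hv_k=\sum_l\ip{h_l,v_k}^2$ has sub-exponential norm $O(\sum_lh_l^\top Y_kh_l)=O(\ip{H,Y_k})$. So by Bernstein's inequality, with probability $1-2e^{-\Omega(c^2r)}$,
\begin{equation}\label{eq:sketch}
|\ip{H,U}-\ip{H,Y_k}|\le c\ip{H,Y_k}.
\end{equation}
By the choice of $L$ and a union bound, the following hold throughout the run with probability $1-\beta$.
\begin{enumerate}
\item[(E1)] In each step $k$, \eqref{eq:sketch} holds for $H=I$, for $H=z_xz_x^\top$ with $x\in S$, and for $H=A_{k-1}$ if $A_{k-1}\succeq0$.
\item[(E2)] Every vector $v_j$ of every chain satisfies $\ip{v_j,z_x}^2\le L\,z_x^\top Y_jz_x$ for all $x\in S$.
\item[(E3)] In lines~\ref{l:tail} and~\ref{l:center}, every noise coordinate is at most $\sigma\sqrt L$ in absolute value.
\end{enumerate}
Assume these events from now on.

\paragraph{Invariants.}
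We show by induction that $w$ is always safe, that $\tr Y_k\le1$ in every step, and that each epoch begins with
\begin{equation}\label{eq:inv}
\|A_0\|\le\lambda,\qquad\|\nu-\mu\|^2\le c\lambda .
\end{equation}
Since $\xi\le c\lambda$, Lemma~\ref{lem:safe} then gives $0\preceq A_G\preceq8c\lambda I$ and $0\preceq A_k\preceq\lambda I$ during the epoch. In the first epoch, $w=1$ on $G$ and $\|\mu\|^2\le R^2\le c\lambda$. Hence $\|A_0\|\le8c\lambda+4\eta R^2\le\lambda$, and \eqref{eq:inv} holds. Also, $\tr Y_1=1/2$ in every epoch.

\paragraph{Good points rarely score high.}
Consider step $k$. By (E1), $\tr U\le2$. Let $\tau_\mu(x)=(x-\mu)^\top U(x-\mu)$, so that $\tau(x)\le2\tau_\mu(x)+4c\lambda$. Let $G_t=\{x\in G:\tau(x)>t\}$. Since $t\ge8c\lambda$, we have $\tau\le4\tau_\mu$ on $G_t$. By (G3), every $f\in[0,1]^{G_t}$ of total at most $2\eta n$ satisfies
\[
\frac1n\sum_xf_x\tau(x)\le8\xi\le8c\lambda=2\eta t .
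\]
If $|G_t|\ge2\eta n$, an $f$ of total exactly $2\eta n$ would violate this. So $|G_t|<2\eta n$, and taking $f=1$ gives
\begin{equation}\label{eq:goodtail}
\frac1n\sum_{x\in G_t}\tau(x)\le8\xi .
\end{equation}

\paragraph{The weights stay safe.}
By~\eqref{eq:goodtail}, line~\ref{l:hard} removes weight at most $8\xi n/(Kt)=2^{1-i}\eta n/K$ from $G$ in each step of epoch $i$. Over all steps and epochs, this sums to at most $4p\eta n/K=\eta n$.

Let $F=\frac1n\sum_Sw(x)\tau(x)\one[\tau(x)>t]$. By (E3), line~\ref{l:tail} returns $F$ to within $c\lambda$. So line~\ref{l:soft} acts only when $F>16c\lambda$. It then removes total weight $nF/(Kt)$. By~\eqref{eq:goodtail}, at most half of this comes from $G$. Hence, over the whole run, line~\ref{l:soft} removes no more weight from $G$ than from $B$, and this is at most $\eta n$. So $w$ stays safe.

Each time line~\ref{l:soft} acts, it removes weight at least $8c\lambda n/(Kt)=2\eta n/K$ from $B$. It therefore acts at most $K/2$ times, and one of the $K$ rounds has an answer of at most $17c\lambda$. As $F$ does not increase within a step, the step ends with $F\le18c\lambda$.

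\paragraph{The trace stays bounded.}
At the end of step $k$, the points of $B$ with $\tau\le t$ contribute at most $\eta t$ to $\ip{A_B,U}$, and the other points of $B$ contribute at most $F$. Thus
\[
\ip{A_k,U}\le8c\lambda\tr U+\eta t+F\le38c\lambda .
\]
The matrix $A_k$ depends on $U$, so we cannot apply~\eqref{eq:sketch} to it directly. Instead, write $A_k=A_{k-1}-D$. Here $D$ is a nonnegative combination of the matrices $z_xz_x^\top$, and $0\preceq D\preceq A_{k-1}\preceq\lambda I$. By (E1), \eqref{eq:sketch} holds for both $A_{k-1}$ and $D$. Since $\tr Y_k\le1$, we obtain $\ip{A_k,Y_k}\le\ip{A_k,U}+2c\lambda\le40c\lambda$. Using $A_k^2\preceq\lambda A_k$,
\[
\tr Y_{k+1}\le\frac{256}{\lambda}\ip{A_k,Y_k}+\frac12\le10240c+\frac12\le1 .
\]

\paragraph{Each epoch halves $\lambda$.}
Let $\Pi=A_p\cdots A_1$. By~\eqref{eq:Y}, $Y_{p+1}\succeq(16/\lambda)^{2p}\,\Pi\Pi^\top/(2m)$. Lemma~\ref{lem:product} and $\tr Y_{p+1}\le1$ now give
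\[
(16\|A_p\|/\lambda)^{2p}\le2m\le2^p,
\]
so $\|A_p\|\le\lambda/8$.

Let $\nu'$ be the new center. By (E3), the noise in line~\ref{l:center} has norm at most $\sqrt{\eta\lambda}/2$. The projection does not increase the distance to $\mu$. So Lemma~\ref{lem:safe} gives
\begin{equation}\label{eq:error}
\|\nu'-\mu\|\le\big(5\sqrt c+8^{-1/2}+\tfrac12\big)\sqrt{\eta\lambda}\le\sqrt{\eta\lambda}.
\end{equation}
In particular, $\|\nu'-\mu\|^2\le c\lambda/2$ and $\|\nu'-\nu\|^2\le4c\lambda$. On $B$, use $(x-\nu')(x-\nu')^\top\preceq2z_xz_x^\top+2\|\nu'-\nu\|^2I$. On $G$, use Lemma~\ref{lem:safe} with center $\nu'$. This yields
\[
\|A(w,\nu')\|\le8c\lambda+2\cdot\frac\lambda8+8\eta c\lambda\le\frac\lambda2 .
\]
So~\eqref{eq:inv} holds for the next epoch, which completes the induction. The last epoch has $\lambda=\xi/c$, and~\eqref{eq:error} gives the claimed accuracy.

\paragraph{Widths and loads.}
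Let $x\in S$ have $w_j(x)>0$. Then $x$ survived line~\ref{l:hard} in step $j$, so $z_x^\top Y_jz_x\le2Kt$ by (E1). By (E2), $\ip{v_j,z_x}^2\le2KtL$ in all later chains of the epoch. Hence the queries in line~\ref{l:mult} have the form
\[
\phi(x)/\sigma=s_x\,w(x)z_x,\qquad s_x^2=O\Big(\frac{L^2m}{\eta\lambda}\Big)\ \text{ whenever }x\in S\text{ and }w(x)>0,
\]
with $w=w_j$. The queries in line~\ref{l:center} have the same form, with $w=w_p$. Points of positive weight have $\|z_x\|\le3R$, and $\frac1n\sum_Sw(x)z_xz_x^\top\preceq(1+\lambda)I$. So these queries have width $O(LR\sqrt{m/(\eta\lambda)}/n)$ and load $O(L^2m(1+1/\lambda)/(\eta n))$.

In line~\ref{l:tail}, $|\phi(x)|/\sigma\le Kt\sqrt L/(c\lambda)=O(L^{3/2}/\eta)$. Within $S$, $\phi$ is supported on the at most $3\eta n$ points of $G_t\cup B$. So the width is $O(L^{3/2}/(\eta n))$ and the load is $O(L^3/(\eta n))$. Since $\lambda\ge\xi$, all queries obey the bounds of Theorem~\ref{thm:filter}. \qed

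\section{Proof of Theorem~\ref{thm:oracle}}\label{app:privacy}

Consider a query with declared bounds $(a,b)$. All three implementations first clip each $u_x=\phi(x)/(n\sigma)$ to norm at most $a$. They then compute a noisy version of $\sum_{x\in S}u_x$, and return it multiplied by $n\sigma$.

\subsection{Concentrated Privacy}

For item 1, add $\cN(0,I)$. The sum has sensitivity at most $2a$, so by Fact~\ref{fact:dp} the whole run is $(2\sum_ia_i^2)$-zCDP. Until some query exceeds its declared width, the run coincides with a run against the admissible oracle that has $\Gamma=I$. This proves the accuracy claim.

\subsection{Pure Privacy}

For item 2, let $\gamma=2a+8b/c$. By hypothesis, these numbers sum to at most $1$ over all queries. We answer each query by Algorithm~\ref{alg:pure}. If any call aborts, the entire algorithm outputs $\bot$ and nothing else.

\begin{algorithm}[ht]
\caption{One-sided Gaussian mechanism}\label{alg:pure}
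\begin{algorithmic}[1]
\State $M\gets\sum_{x\in S}u_xu_x^\top$.
\State If $\|M\|\ge4b$, abort. \label{l:test}
\State \Return a draw from $\cN\big(\sum_{x\in S}u_x,\ I-M/\gamma\big)$.
\end{algorithmic}
\end{algorithm}

When the test passes, $(1-c/2)I\preceq I-M/\gamma\preceq I$. Forming $M$ costs $T(N,m)$. The test asks whether $4bI-M$ is positive definite. Both the test and the sampling can be done by recursive block Cholesky factorization, in time $\tO(T(m,m))$.

Let $f_S$ be the density of the output on $S$, with $f_S=0$ if the mechanism aborts.

\begin{lemma}\label{lem:onesided}
For every dataset $S$ and every point $x$, we have $f_{S\cup\{x\}}\le e^\gamma f_S$ pointwise.
\end{lemma}

\begin{proof}
We may assume that $S\cup\{x\}$ passes the test. Then so does $S$. Let $u=u_x$, and let $\Gamma$ and $\Gamma'=\Gamma-uu^\top/\gamma$ be the covariances used on $S$ and on $S\cup\{x\}$. Write an output as $\sum_{x'\in S}u_{x'}+y$. Then
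\begin{align*}
y^\top\Gamma^{-1}y&=\max_v\ \big(2\ip{v,y}-v^\top\Gamma v\big)\\
&=\max_v\ \Big(2\ip{v,y-u}-v^\top\Gamma'v+2\ip{v,u}-\frac{\ip{v,u}^2}{\gamma}\Big)\\
&\le(y-u)^\top\Gamma'^{-1}(y-u)+\gamma,
\end{align*}
because $2s-s^2/\gamma\le\gamma$ for all real $s$. Also,
\[
\frac{\det\Gamma}{\det\Gamma'}=1+\frac{u^\top\Gamma'^{-1}u}{\gamma}\le1+\frac{2a^2}{\gamma}\le e^{\gamma/2}.
\]
So the ratio of the two densities is at most $e^{\gamma/2}e^{\gamma/4}\le e^\gamma$.
\end{proof}

Fix the coins of the query algorithm. The same earlier answers lead to the same next query on $S$ and on $S\cup\{x\}$. So we may multiply the bound of Lemma~\ref{lem:onesided} along any transcript without an abort. It follows that adding a point to $S$ multiplies the probability of any set of outputs $E\not\ni\bot$ by at most $e$.

The full implementation outputs $\bot$ at once with probability $0.01$. Otherwise it subsamples $S$ from $X$ a single time, and runs the query algorithm on $S$. We now follow~\cite{GKKMS24}, treating $\bot$ separately. Let $P_X$ be the law of the output. Let $X,X'$ be neighbors, and let $X_0$ consist of their $N-1$ common entries. Condition on whether the remaining entry is sampled. For $E\not\ni\bot$, this gives
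\[
(1-q)P_{X_0}(E)\le P_X(E)\le(1-q+qe)P_{X_0}(E),
\]
and likewise for $X'$. Hence $P_X(E)\le(1+4q)P_{X'}(E)$, and symmetrically. Taking $E$ to be the set of all outputs other than $\bot$, we get
\[
P_X(\bot)\le P_{X'}(\bot)+4q\le(1+400q)P_{X'}(\bot),
\]
since $P_{X'}(\bot)\ge0.01$. As $q=\eps/400$, the implementation is $\eps$-DP.

For accuracy, consider the oracle that uses $\Gamma=I-M/\gamma$ on queries within their declared bounds, and $\Gamma=I$ on all others. This oracle is admissible. Apart from the initial coin, the implementation coincides with it until a declared bound is violated. So the implementation is accurate with probability at least $0.99-\beta$.

\subsection{Approximate Privacy}

For item 3, we approximate a pure mechanism using only products with $M$. Let $\ell=\lceil C\log(mQ/\delta)\rceil$. Add a second test to Algorithm~\ref{alg:pure}: draw a fresh, secret $g\sim\cN(0,I)$, and abort unless $g^\top(M/2b)^\ell g\le1$.

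If $M$ has eigenvalues $\lambda_j$, this test passes with probability $\Pr[\sum_j(\lambda_j/2b)^\ell g_j^2\le1]$. Adding a point decreases no eigenvalue, so it does not increase this probability. The new test multiplies $f_S$ by this probability, so Lemma~\ref{lem:onesided} still holds, and the resulting algorithm is still $\eps$-DP. If $\|M\|\le b$, the new test fails with probability at most $m2^{-\ell}$, by Markov's inequality.

Now make two changes. First, omit line~\ref{l:test}. If $\|M\|\ge4b$, the new test passes with probability at most $\Pr[g_1^2\le2^{-\ell}]\le2^{-\ell/2}$. Second, generate the noise as $P(M/\gamma)g'$, where $g'\sim\cN(0,I)$ and $P$ is the degree-$\ell$ Taylor polynomial of $\sqrt{1-s}$. If $\|M\|<4b$, this changes the covariance by $O(2^{-\ell})$ in norm. By Pinsker's inequality, it changes the law of the answer by $O(\sqrt m\,2^{-\ell})$ in total variation.

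Summing over the queries, on every input the modified algorithm is within total variation distance $\delta/4$ of an $\eps$-DP algorithm. It is therefore $(\eps,(1+e^\eps)\delta/4)$-DP, and hence $(\eps,\delta)$-DP. Its failure probability exceeds that of item 2 by at most $Qm2^{-\ell}+\delta/4\le0.01$. Each query uses $O(\ell)$ products with $M=\Phi D\Phi^\top$, where $D$ is a diagonal matrix determined by the column norms of $\Phi$. \qed

\section{Fast Implementations for Tensor Inputs}

It remains to run Algorithm~\ref{alg:cov} without writing down the $d^2$ entries of each $Z(x)$. The identities used in~\cite{CDGW19,LY20} suffice.

\begin{lemma}\label{lem:tensor}
With the oracle of item 1 of Theorem~\ref{thm:oracle}, a call to \textsc{Refine} takes time $\tO(T(N,d))$. With the oracle of item 3, it takes time $\tO(T(N,d)\log1/\delta)$.
\end{lemma}

\begin{proof}
Factoring $\oS$, inverting $V$ and testing positive definiteness cost $\tO(T(d,d))$. One more product gives the matrix $\mathbf Y$ with columns $y_x=V^{-1}x$, and $Z(x)=y_xy_x^\top/\sqrt2$.

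Two operations now cost $O(T(N,d))$ each. For a symmetric matrix $H$, all the numbers $\ip{H,Z(x)}=y_x^\top Hy_x/\sqrt2$ can be read off from $H\mathbf Y$. For scalars $f_x$, we have $\sum_xf_xZ(x)=\mathbf Y\diag(f)\mathbf Y^\top/\sqrt2$.

The first operation gives all the inner products $\ip{v_j,Z(x)-\nu}$. From these we get the scores, the weights and the scalar queries. Every other query of \textsc{Filter} has the form $\phi(x)=f_x\,(Z(x)-\nu)$, with $f_x$ already computed. So a product with $\Phi$ or $\Phi^\top$ is one of the two operations, plus a rank-one correction. Finally, the column norms follow from
\[
\|Z(x)-\nu\|_F^2=\tfrac12\|y_x\|^4-2\ip{\nu,Z(x)}+\|\nu\|_F^2 .
\]
Since \textsc{Filter} makes polylogarithmically many queries, the lemma follows.
\end{proof}

\end{document}
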